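\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gN}{\mathfrak{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\Bbar}{\overline{B}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\quo}{quo}
\DeclareMathOperator{\rmd}{rem}
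\DeclareMathOperator{\init}{in}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Crystalline representations of small slope]{Reductions of crystalline
representations of small slope over extensions of $\Qp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all the semisimplified mod $p$ reductions of two-dimensional
crystalline representations of $\Gal(\overline{K}/K)$ with arbitrary regular
Hodge--Tate weights and small positive slope. If $K\neq\Qp$ is totally ramified
over $\Qp$, we treat the whole range of slopes less than one, as Buzzard and Gee
did for $\Qp$. For a general $p$-adic field we treat the slopes below an
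explicit bound which depends only on the ramification index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Qp$. A crystalline representation $V$ of
$G_K$ is specified by a small amount of linear algebra, but it is difficult to
read off from this data its semisimplified reduction $\Vbar$ modulo $p$. If $V$
is two-dimensional and its smaller Hodge--Tate weights are $0$, the basic
invariant is the \emph{slope} of $V$. This is the least valuation of an
eigenvalue of the linearised crystalline Frobenius, where a uniformiser of $K$
has valuation one. The representations of slope zero are ordinary, and their
reductions are evident.

For $K=\Qp$ and slopes strictly between $0$ and $1$, the problem was solved in
all weights by Buzzard and Gee \cite{BG09,BG13} (for $p>2$). Apart from one
exceptional family of slope $1/2$, the reduction is irreducible, and its
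restriction to inertia depends only on the weight modulo $p-1$. Their method has
since been carried to many larger slopes; see \cite{BGV} and the references
there. It rests on the $p$-adic local Langlands correspondence for $\GL_2(\Qp)$,
which is not available for any other field.

For $K\neq\Qp$ much less has been established. Gee, Liu and Savitt
\cite{GLS14,GLS15} determine the possible reductions when $p>2$ and the weights
are at most $p$. Over unramified fields there are explicit calculations for
slopes which are large compared to the weights, such as \cite{Guz}, and Bhatt,
Gee and Kisin \cite{BGK} give general constraints in terms of the weights alone.
Ganguli and Kumar \cite{GK} find Serre weights for representations attached to
certain Hilbert and unitary eigenforms of small slope. We know of no field
$K\neq\Qp$ for which the local problem has been solved in all weights for a
fixed range of positive slopes.

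In this paper we solve it for every $K$ and every $p$. Let $e$ be the
ramification index of $K$, and let $\{0,h_\kappa\}$, with $h_\kappa\geq1$, be
the labelled Hodge--Tate weights. We define an explicit set $\cR(h)$ of
semisimple mod $p$ representations (Definition \ref{def:R}). It is given by
Schein's recipe \cite{Sch} for a single Serre weight, with the ordinary entry
left out. If $K\neq\Qp$ is totally ramified, we prove that $\cR(h)$ is exactly
the set of reductions of the representations whose slope lies strictly between
$0$ and $1$ (Theorem \ref{thm:ramified}). Thus there is no exceptional family
over these fields. For arbitrary $K$, and for each $a$ of positive valuation
less than $1/(3e+9)$, we prove that $\cR(h)$ is exactly the set of reductions of
the representations with Frobenius eigenvalue $a$ (Theorem \ref{thm:general}).
The constant $1/(3e+9)$ is an artefact of our estimates, and when the residue
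field of $K$ is not $\F_p$ we do not reach the full range of slopes less than
one.

Both proofs are local. The Frobenius eigenvector of small slope puts Kisin's
$\varphi$-module over the open unit disc \cite{Kis} in triangular form, in the
spirit of \cite{Col}. After a modification at the centre of the disc, the
weights appear on the diagonal only through a bounded power of the coordinate
$u$ and a product of factors $(1-\pi/u)^{h-1}$. Such a product is close to $1$
on $|u|>|\pi|$, however large $h$ may be. The issue is therefore to control the
off-diagonal entry, and for this we use the differential equation satisfied by
Frobenius.

In the totally ramified case we study this equation on a single circle, and
carry the resulting information to the boundary of the disc by concavity. In the
general case we solve the equation by successive approximation, and show that
the solution is a small perturbation of a potentially Barsotti--Tate module of
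tame type. This also produces representations with prescribed reduction, since
modules of the latter kind can be written down explicitly, as was done by Gee
and Savitt in \cite{GS}.

The paper is arranged as follows. Section \ref{sec:notation} fixes notation and
defines $\cR(h)$. In section \ref{sec:BK} we recall Kisin's theory, derive the
differential equation, and describe $\cR(h)$ in terms of $\varphi$-modules.
Section \ref{sec:necessary} shows that $\Vbar\in\cR(h)$ in the totally ramified
case. Section \ref{sec:models}, which is independent of section
\ref{sec:necessary}, contains the comparison with Barsotti--Tate modules and the
construction of lifts. The main theorems are stated and proved in section
\ref{sec:main}.

\section{Notation and conventions}\label{sec:notation}

The prime $p$ is arbitrary. Let $K$ have ramification index $e$ and residue
field of order $q=p^f$. Let $K_0$ be its maximal unramified subfield, fix a
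uniformiser $\pi$, and let $v$ be the valuation on $\Qpbar$ with $v(p)=e$. Our
coefficient field is a finite extension $L$ of $\Qp$ containing all conjugates
of $K$, with integers $\OO$, maximal ideal $\m$ and residue field $\F$. We
enlarge $L$ whenever convenient.

Index the embeddings $\sigma_j:K_0\to L$ by $j\in\Z/f\Z$, so that
$\sigma_j^p=\sigma_{j-1}$ on the residue field. Let $S_j$ be the set of
embeddings $\kappa:K\to L$ extending $\sigma_j$, and put
\[
\pi_\kappa=\kappa(\pi),\qquad E_j=\prod_{\kappa\in S_j}(u-\pi_\kappa).
\]
Thus $E_j\equiv u^e \bmod p$ and $v(E_j(0))=e$. Let $\omega_j$ be the
fundamental character of $I_K$ attached to $\sigma_j$, defined by the action on
$\pi^{1/(q-1)}$. Let $\omega'_j$, for $j\in\Z/2f\Z$, be the fundamental
characters of the unramified quadratic extension, indexed so that
$(\omega'_j)^p=\omega'_{j-1}$ and $\omega'_j\omega'_{j+f}=\omega_j$.

Fix integers $h=(h_\kappa)$ with $h_\kappa\geq 1$. A crystalline representation
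$V:G_K\to\GL_2(\Qpbar)$ has \emph{weight $h$} if its labelled Hodge--Tate
weights are $\{0,h_\kappa\}$, the cyclotomic character having weight $1$. Every
crystalline $V$ with regular weights is a twist of one of this form. The
\emph{Frobenius eigenvalues} of $V$ are the eigenvalues of $\varphi^f$ on
$D_{\mathrm{cris}}(V^\vee)$. Their valuations add up to $\sum h_\kappa$, and the
smaller valuation is the \emph{slope} of $V$. We write $\Vbar$ for the
semisimplified reduction of $V$.

Put $H_j=\sum_{\kappa\in S_j}h_\kappa$. There are unique integers
$0\leq\gamma_j\leq p-1$, not all zero, such that the integers $N_j=e+\gamma_j$
satisfy $\prod_j\omega_j^{H_j}=\prod_j\omega_j^{N_j}$. Equivalently,
\begin{equation}\label{eq:M}
H_j-N_j=pM_{j-1}-M_j
\end{equation}
for integers $M_j$. We have $(q-1)M_j=\sum_{i=0}^{f-1}p^i(H_{j-i}-N_{j-i})$. So
all $M_j\geq 0$, unless every $h_\kappa$ is $1$, in which case all
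$\gamma_j=p-1$ and all $M_j=-1$. Let
\[
\Sigma_j=\{0,\dots,e-1\}\cup\{\gamma_j+1,\dots,N_j\}.
\]
This set is stable under $n\mapsto N_j-n$.

\begin{defn}\label{def:R}
The set $\cR(h)$ consists of the continuous representations
$G_K\to\GL_2(\Fpbar)$ which, for some integers $n_j\in\Sigma_j$, are either
\begin{enumerate}
\item sums of two characters, with restriction to inertia
$\prod_j\omega_j^{n_j}\oplus\prod_j\omega_j^{N_j-n_j}$, where the tuple $(n_j)$
is neither $(0)$ nor $(N_j)$; or
\item irreducible, with restriction to inertia $\psi\oplus\psi^q$, where
$\psi=\prod_{j=0}^{f-1}(\omega'_j)^{n_j}(\omega'_{j+f})^{N_j-n_j}$.
\end{enumerate}
\end{defn}

The Serre weight to which this corresponds in \cite{Sch} is
$\bigotimes_j\operatorname{Sym}^{\gamma_j}$; we will not need this
interpretation.

For a Laurent series $F=\sum F_ku^k$ over $L$ and $\rho\geq0$, put
$v_\rho(F)=\inf_k(v(F_k)+k\rho)$. For matrices and tuples we take the minimum
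over the entries. Where $F$ converges, $v_\rho(F)$ is a concave, piecewise
affine function of $\rho$ with rational break points. If $\rho$ is irrational
and $F\neq0$, the infimum is attained at a unique exponent $\deg_\rho F$, which
is the derivative of this function. Let $\HH$ be the ring of power series over
$L$ converging on the disc $v(u)>0$. It is a B\'ezout domain with unit group
$L^\times(1+u\OO[[u]])$. Let $\HH_\rho$ be the ring of power series converging
on $v(u)\geq\rho$. We write $\varphi(F)(u)=F(u^p)$ and $\partial=u\,d/du$.

\section{Breuil--Kisin modules}\label{sec:BK}

\subsection{Triangular bases}\label{sec:triangular}

By a $\varphi$-module over one of our rings of series we mean a tuple
$\cM=(\cM_j)_{j\in\Z/f\Z}$ of finite free modules with semilinear maps
$\varphi:\cM_{j-1}\to\cM_j$. We call a $\varphi$-module over $\HH$
\emph{\'etale} if, over the Robba ring, it has a basis in which the matrices of
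$\varphi$ and their inverses are series with coefficients in $\OO$. Put
$K_\infty=K(\pi^{1/p^\infty})$. We use the following results.

\begin{thm}[Kisin, Kedlaya]\label{thm:kisin}\leavevmode
\begin{enumerate}
\item There is an exact equivalence $D\mapsto\cM(D)$ from effective filtered
$(\varphi,N)$-modules with $L$-coefficients to pairs $(\cM,\nabla)$ of the
following kind. Here $\cM$ is a $\varphi$-module over $\HH$ such that
$\cM_j/\HH\varphi(\cM_{j-1})$ is killed by a power of $E_j$, and $\nabla$ is a
derivation of each $\cM_j$ over $\partial$, with at most simple poles at the
zeros of the $\varphi^n(E_{j-n})$ for $n\geq0$, such that
$\nabla\varphi=p\varphi\nabla$.
\item $D$ is weakly admissible if and only if $\cM(D)$ is \'etale. In that case
$\cM(D)=\HH\otimes\gM$ for a $\varphi$-module $\gM$ over $\OO[[u]]$, and
$\gM[1/p]$ is functorial in $\cM(D)$.
\item Let $D=D_{\mathrm{cris}}(V^\vee)$. Reducing modulo $\m$ the matrices of
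$\varphi$ in any basis as in the definition of \'etaleness gives an \'etale
$\varphi$-module over $\F((u))$. The representation of $G_{K_\infty}$
contravariantly attached to it has semisimplification $\Vbar|_{G_{K_\infty}}$.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[1.2.15, 1.3.8, 1.3.13, 2.1.5]{Kis}. In (3), any two such bases span
commensurable lattices by \cite[Thm.~6.3.3]{Ked}.
\end{proof}

Since $G_{K_\infty}$ surjects onto the tame quotient of $G_K$, semisimple mod
$p$ representations of the two groups are the same thing, and we identify them.

From now on $a$ is an element of $L$ whose valuation $s=v(a)$ satisfies $0<s<1$.
By \emph{constants} we mean elements $a_j\in\OO$ and $\delta_j\in\OO^\times$
with $\prod a_j=a$. Given constants, let $\cM^{(1)}$ and $\cM^{(2)}$ be the rank
one objects in Theorem \ref{thm:kisin}(1) on which $\varphi$ is given by $a_j$
and by $\delta_ja_j^{-1}\prod_{\kappa\in S_j}(u-\pi_\kappa)^{h_\kappa}$
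respectively.

Suppose that $V$ has weight $h$ and Frobenius eigenvalue $a$. As $s<1$, weak
admissibility forces all the filtration jumps of a rank one submodule with
eigenvalue $a$ to be $0$. Hence $\cM(D_{\mathrm{cris}}(V^\vee))$ is an extension
of $\cM^{(2)}$ by $\cM^{(1)}$ for suitable constants. It is non-split, because
the direct sum is not weakly admissible when $s>0$.

Let $\cM$ be any such extension, and write a basis of $\cM_j$ adapted to it as
$\x_j,\,u^{M_j}\y_j$. By \eqref{eq:M} we have
\[
\varphi(\x_{j-1})=a_j\x_j,\qquad \varphi(\y_{j-1})=b_j\x_j+d_j\y_j,
\]
where $b_j\in u^{-pM_{j-1}}\HH$ and
\[
d_j=\delta_ja_j^{-1}u^{\gamma_j}E_j\epsilon_j,\qquad
\epsilon_j=\prod_{\kappa\in S_j}(1-\pi_\kappa/u)^{h_\kappa-1}.
\]
Whatever the weights, we have
\begin{equation}\label{eq:eps}
v_\rho(\epsilon_j-1)\geq1-\rho\qquad(0<\rho<1).
\end{equation}
The connection has the form
\[
\nabla\x_j=0,\qquad
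\nabla\y_j=\frac{a_jw_j}{\delta_jE_j}\,\x_j+\lambda_j\y_j,\qquad
\lambda_j=-\sum_{n\geq0}p^n\varphi^n\Bigl(\frac{\partial d_{j-n}}{d_{j-n}}\Bigr),
\]
with $u^{M_j}w_j$ holomorphic on $v(u)>1/p$. The relation
$\nabla\varphi=p\varphi\nabla$ amounts to
\begin{equation}\label{eq:ode}
u^{\gamma_j}\epsilon_jw_j+\partial b_j-p\varphi(\lambda_{j-1})b_j
=c_j\varphi(w_{j-1}),\qquad
c_j=\frac{pa_ja_{j-1}}{\delta_{j-1}\varphi(E_{j-1})}.
\end{equation}
The functions $E_j\lambda_j$, $\varphi(\lambda_j)$ and $c_j$ are holomorphic on
$v(u)>1/p$, and the last two are series in $u^p$. We have
$v(c_j(0))=v(a_ja_{j-1})$, and for $1/p<\rho<1$,
\begin{equation}\label{eq:sizes}
v_\rho(E_j\lambda_j)\geq e\rho,\qquad v_\rho(p\varphi(\lambda_j))\geq e,\qquad
v_\rho(c_j/c_j(0)-1)\geq p\rho-1.
\end{equation}
Replacing $\y_j$ by $\y_j+g_j\x_j$, with $g_j\in L[u^{\pm1}]$, replaces $b_j$ by
$b_j+a_j\varphi(g_{j-1})-d_jg_j$. Equation \eqref{eq:ode} still holds in the new
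basis, though the poles of $b_j$ and $w_j$ at $0$ may have higher order.

Conversely, suppose that $b_j\in u^{-pM_{j-1}}\HH$ and
$w_j\in u^{-M_j}\HH_{2/3}$ satisfy \eqref{eq:ode}. Using this equation
repeatedly, we continue $w_j/E_j$ to the open disc, with at most simple poles at
the zeros of the $\varphi^n(E_{j-n})$ and no other poles away from $0$. So
$(b_j,w_j)$ defines an extension of $\cM^{(2)}$ by $\cM^{(1)}$, whose class is a
linear function of $(b_j,w_j)$.

\subsection{\'Etale $\varphi$-modules modulo $p$}\label{sec:modp}

Let $\Dbar$ be an \'etale $\varphi$-module over $\F((u))$. For $m\in\Dbar_j$ put
\[
\theta(m)=\lim_{n\to\infty}p^{-n}\ord_u(\varphi^nm),
\]
where the order is measured in any fixed basis. A map of $\varphi$-modules does
not decrease $\theta$.

If $\Dbar$ has rank one and $\varphi(m_{j-1})$ is a unit multiple of
$u^{n_j}m_j$, then $n_j=p\theta(m_{j-1})-\theta(m_j)$, and the associated
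character is $\prod\omega_j^{n_j}$ on inertia \cite[\S6]{GLS14}. Two tuples
$(n_j)$ give the same inertial character exactly when they are related by
multiplying the $m_j$ by powers of $u$.

Now let $\Dbar$ be absolutely irreducible of rank two. Then $\Dbar_j$ has a
basis $m_j,m_{j+f}$, with indices in $\Z/2f\Z$, such that
$\varphi(m_{j-1})\in\F^\times u^{n_j}m_j$. The inertial characters are
$\psi=\prod_{j\in\Z/2f\Z}(\omega'_j)^{n_j}$ and $\psi^q$. The condition
$\psi\neq\psi^q$ says that $\theta(m_j)-\theta(m_{j+f})\notin\Z$. So every
non-zero $m\in\Dbar_j$ has a unique \emph{leading monomial}, a multiple of
$u^km_j$ or $u^km_{j+f}$ on which $\theta$ is least. It has the same value of
$\theta$ as $m$, and its formation commutes with $\varphi$.

For a lattice $\Lambda\subset\Dbar_j$, let $\init(\Lambda)$ be the lattice
spanned by the leading monomials of its elements. Elements of $\Lambda$ whose
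leading monomials form a basis of $\init(\Lambda)$ form a basis of $\Lambda$,
and therefore $\bigwedge^2\init(\Lambda)=\bigwedge^2\Lambda$. (This is a simple
instance of a degeneration used in \cite{CN} and \cite{BGK}.)

Put $\Delta_j=\diag(1,u^{\gamma_j})$. Our matrices act on column vectors.

\begin{lem}\label{lem:shape}
Let $\Bbar_j\in M_2(\F[[u]])$ have determinant of order $e$ and second column
divisible by $u$. Suppose that the upper left entry of some $\Bbar_j$ is also
divisible by $u$. Then the semisimple representation attached to the
$\varphi$-module $\Dbar$ with matrices $\Bbar_j\Delta_j$ lies in $\cR(h)$. Every
element of $\cR(h)$ arises in this way, from diagonal or antidiagonal matrices
$\Bbar_j$ whose non-zero entries are monomials.
\end{lem}

\begin{proof}
Write $\Bbar_j\Delta_j=C_j\diag(1,u^{\gamma_j+1})$, so that $C_j$ is integral
with determinant of order $e-1$. Let $\Lambda_j$ be the standard lattice.

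Suppose that $\Dbar$ has a stable line, with generators $m_j$ primitive in
$\Lambda_j$ and exponents $n_j$. Each coordinate of $m_{j-1}(u^p)$ is a unit or
is divisible by $u^p$. So $\diag(1,u^{\gamma_j+1})m_{j-1}(u^p)$ has order $0$ or
$\gamma_j+1$. Multiplication by $C_j$ raises the order by between $0$ and $e-1$,
whence $n_j\in\Sigma_j$. The quotient has exponents $N_j-n_j$. The hypotheses
make $\varphi^f$ nilpotent on $\Lambda_j/u\Lambda_j$, so neither tuple of
exponents is zero.

Suppose that $\Dbar$ is irreducible. Let $\Lambda'_j\subset\Lambda_j$ consist of
the vectors with first coordinate divisible by $u$. It has colength one, and
$\varphi(\Lambda_{j-1})\subset\Lambda_j$ and
$\varphi(\Lambda'_{j-1})\subset u^{\gamma_j+1}\Lambda_j$. The same is true of
$\init(\Lambda_j)$ and $\init(\Lambda'_j)$. In monomial bases of the
$\init(\Lambda_j)$, the exponents $n_j$ and $n_{j+f}$ are therefore non-negative
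with sum $N_j$, and one of them is at least $\gamma_j+1$. So $n_j\in\Sigma_j$.

Conversely, an element of $\cR(h)$ has a monomial basis with exponents $n_j$ and
$N_j-n_j$. Order the basis of $\Dbar_{j-1}$ so that the exponent of its first
vector is at most $e-1$. The matrices then have the form $\Bbar_j\Delta_j$ with
second column of $\Bbar_j$ divisible by $u$. If every upper left entry were a
unit, the first basis vectors would span a stable line with all exponents zero,
which Definition \ref{def:R} excludes.
\end{proof}

\section{Necessary conditions in the totally ramified case}\label{sec:necessary}

In this section $f=1$ and $e\geq2$, and we drop the index $j$. Thus
$1\leq\gamma\leq p-1$ and $N=e+\gamma\geq3$. Let $V$ have weight $h$ and
Frobenius eigenvalue $a$, with $0<s<1$, and let $\cM=\HH\otimes\gM$ and $\x,\y$
be as in section \ref{sec:triangular}. Put
\[
t=\gamma\ \text{ if }\gamma\geq2,\qquad t=0\ \text{ if }\gamma=1,
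\]
and fix an irrational number $r$ with $\max(s,1/2)<r<1$.

\subsection{Valuations compatible with Frobenius}

Use a basis of $\gM$ to define $v_\rho$ on $\cM[1/u]$. The matrix of $\varphi$
is integral, and its determinant is a unit times
$\prod(u-\pi_\kappa)^{h_\kappa}$. Hence
$v_\rho(m)\leq v_{\rho/p}(\varphi m)\leq v_\rho(m)+H\rho/p$. It follows that
\[
\nu^{(n)}_\rho(m)=v_{\rho/p^n}(\varphi^nm)
\]
converges as $n\to\infty$, uniformly in $m\neq0$, to a limit $\nu_\rho(m)$.
(This is an elementary form of the Gauss valuations of \cite{FF}.) The function
$\nu_\rho$ is ultrametric, and
\[
\nu_\rho(Fm)=v_\rho(F)+\nu_\rho(m),\qquad \nu_\rho(\varphi m)=\nu_{p\rho}(m).
\]
For fixed $m\neq0$ it is concave, hence continuous, in $\rho>0$. We write
$\nu'_\rho(m)$ for its left derivative. We will often use the fact that if
$\nu_r(m)<\nu_r(m')$, then $\nu_\rho(m+m')=\nu_\rho(m)$ for all $\rho$ near $r$.

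Put $\mu=\nu'_r(\x)$. Since $\nu_{p\rho}(\x)=\nu_\rho(\x)+s$, we have
$\nu'_{pr}(\x)=\mu/p$. Concavity on $[r,pr]$ gives
$\mu/p\leq s/((p-1)r)\leq\mu$, and so
\begin{equation}\label{eq:mu}
0<\mu<p/(p-1).
\end{equation}
For irrational $\rho>0$ put
\[
Q(\rho)=\sup\{\nu_\rho(\y+g\x):g\in L[u^{\pm1}]\}.
\]
This is finite, because $\x\wedge(\y+g\x)$ is independent of $g$. Our aim is to
show that $Q$ increases quickly somewhere.

\subsection{The off-diagonal entry}

We allow ourselves to replace $\y$ by $\y+g\x$ with $g\in L[u^{\pm1}]$. Call
$\y$ \emph{reduced} if no exponent occurring in $b$ is a negative multiple of
$p$. We then write
\[
b=b_0+b'+b'',
\]
where $b_0$ is constant, the exponents in $b'$ are prime to $p$, and those in
$b''$ are positive multiples of $p$. The following lemma is the only place where
the connection is used in this section.

\begin{lem}\label{lem:key}
Let $\y$ be reduced. If $b'\neq0$ and $\deg_rb'\leq t$, then
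\[
v_r(b')\geq\min\{v(b_0)+Nr-2s,\ v_r(b'')+e\}.
\]
In particular, if $b\neq0$ then $\deg_rb\geq0$.
\end{lem}

\begin{proof}
Suppose that the inequality fails. Put $W=w+\delta a^{-2}b_0E\lambda$, so that
$c\varphi(W)=c\varphi(w)+p\varphi(\lambda)b_0$. Then \eqref{eq:ode} reads
\[
u^\gamma\epsilon W=-\partial b'+c\varphi(W)
+\bigl[\delta a^{-2}b_0u^\gamma\epsilon E\lambda-\partial b''
+p\varphi(\lambda)(b'+b'')\bigr].
\]
By \eqref{eq:sizes} and our assumption, the bracket has valuation greater than
$v_r(b')=v_r(\partial b')$. The series $\partial b'$ and $c\varphi(W)$ have no
exponent in common. So $W\neq0$, and the dominant term of $u^\gamma\epsilon W$
at $r$ is the more dominant of their two dominant terms. In particular
\begin{equation}\label{eq:W}
v_{pr}(W)-v_r(W)\geq\gamma r-2s,
\end{equation}
with equality if the dominant term comes from $c\varphi(W)$. On the other hand,
concavity gives
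\begin{equation}\label{eq:Wconc}
(p-1)r\deg_{pr}W\leq v_{pr}(W)-v_r(W)\leq(p-1)r\deg_rW.
\end{equation}
As $s<r$, these imply that $\deg_rW\geq1$ if $\gamma\geq2$, and that
$\deg_rW\geq0$ if $\gamma=1$. In both cases $\gamma+\deg_rW>t\geq\deg_rb'$. So
the dominant term does come from $c\varphi(W)$, and
$p\deg_{pr}W=\gamma+\deg_rW>0$. Now equality in \eqref{eq:W} and the first
inequality of \eqref{eq:Wconc} give $\gamma r-2s\geq(p-1)r$. This is impossible,
since $\gamma\leq p-1$.

For the last assertion, if $\deg_rb<0$ then $\deg_rb'<0$, and $v_r(b')$ is less
than both $v(b_0)$ and $v_r(b'')$. This contradicts the first assertion, as
$Nr>2s$.
\end{proof}

\begin{lem}\label{lem:gauge}
There is a reduced $\y$ with $\nu_r(\y)>Q(r)-2(r-s)$.
\end{lem}

\begin{proof}
Start with any $\y_0$ satisfying the inequality. Let $n$ be large, and let $g$
lie in the span of $u^{-n},\dots,u^{-1}$. The part of $a\varphi(g)-dg$ whose
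exponents are negative multiples of $p$ lies in the span of
$u^{-pn},\dots,u^{-p}$. If $g\neq0$ this part is non-zero, because
\[
v_r(a\varphi(g))\leq s+v_r(g)<Nr-s+v_r(g)=v_r(dg).
\]
By counting dimensions we can therefore choose $g$ so that $\y=\y_0+g\x$ is
reduced.

We claim that $\nu_r(\y)\geq\nu_r(\y_0)$. If not, then
$\nu_\rho(\y)=\nu_\rho(g\x)$ near $r$, so that $\nu'_r(\y)\leq\mu-1<1/(p-1)$.
Hence
\[
\nu_r(\varphi\y)=\nu_{pr}(\y)<\nu_r(\y)+r<\nu_r(d\y).
\]
As $\varphi\y=b\x+d\y$, we get $b\neq0$ and $\nu_{p\rho}(\y)=\nu_\rho(b\x)$ near
$r$. Lemma \ref{lem:key} and \eqref{eq:mu} now give
\[
\nu'_{pr}(\y)=(\deg_rb+\mu)/p\geq\mu/p>\mu-1\geq\nu'_r(\y),
\]
contrary to concavity.
\end{proof}

\begin{prop}\label{prop:growth}
There are irrational numbers $0<\rho_1<\rho_2<p$ with
\[
Q(\rho_2)-Q(\rho_1)>\frac{t}{p-1}(\rho_2-\rho_1).
\]
\end{prop}

\begin{proof}
Suppose not. Choose $\y$ as in Lemma \ref{lem:gauge}, and put $Y=\nu_r(\y)$.
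Since $e\geq2$, we have
\[
Q(pr)\leq Q(r)+tr<Y+\gamma r+2(r-s)\leq Y+Nr-2s<\nu_r(d\y).
\]
Now $Q(p\rho)=\sup_g\nu_\rho\bigl((b+a\varphi(g))\x+d\y\bigr)$, and
$\sup_gv_\rho(b+a\varphi(g))=v_\rho(b')$. It follows that
$\nu_r(b'\x)<\nu_r(d\y)$, and that $Q(p\rho)=\nu_\rho(b'\x)$ for irrational
$\rho$ near $r$. Thus
\begin{equation}\label{eq:bprime}
\nu_r(b'\x)<Y+Nr-2s.
\end{equation}
Taking the left derivative at $r$, and using our assumption again, we get
$\deg_rb'+\mu\leq pt/(p-1)\leq t+1$. So $\deg_rb'\leq t$.

We also have $\nu_r(b\x)\leq\nu_r(b'\x)<\nu_r(d\y)$. Hence
$\nu_{p\rho}(\y)=\nu_\rho(b\x)$ near $r$, and $\nu'_{pr}(\y)>0$ by Lemma
\ref{lem:key}. By concavity,
\[
\nu_r(b_0\x)\geq\nu_r(b\x)=\nu_{pr}(\y)>Y.
\]
With \eqref{eq:bprime} this gives $v_r(b')<v(b_0)+Nr-2s$. Lemma \ref{lem:key}
therefore forces $v_r(b')\geq v_r(b'')+e$.

Put $\z=\y-a^{-1}b_0\x$. Then $\nu_r(\z)\geq Y-s$ and
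$\varphi\z=(b'+b'')\x+d\y$. So $\nu_{p\rho}(\z)=\nu_\rho(b''\x)$ near $r$, and
$\nu'_{pr}(\z)>1$ because $\deg_rb''\geq p$. By concavity once more,
\[
\nu_r(b'\x)\geq e+\nu_{pr}(\z)\geq e+Y-s+(p-1)r>Y+Nr-2s.
\]
This contradicts \eqref{eq:bprime}.
\end{proof}

\subsection{Passage to the reduction}

Let $\Dbar=(\gM/\m\gM)[1/u]$. We obtain lattices in $\Dbar$ by modifying $\gM$
at $u=0$; a different modification at this point is used in \cite{BGK}.

\begin{prop}\label{prop:lattices}
There are lattices $\Lambda'\subset\Lambda$ in $\Dbar$, with $\Lambda'$ of
colength one, such that the determinant of $\varphi$ in a basis of $\Lambda$ has
order $N$, and
\[
\theta>0\ \text{ on }\Lambda,\qquad \theta>t/(p-1)\ \text{ on }\Lambda'.
\]
\end{prop}

\begin{proof}
Define $Q^{(n)}$ as we did $Q$, using $\nu^{(n)}$. Fix $n$ so large that
$Q^{(n)}$ satisfies the inequality of Proposition \ref{prop:growth}, and that
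$\nu^{(n)}_{p^2}(\x)>\nu^{(n)}_p(\x)$. By concavity $\nu^{(n)}_\rho(\x)$ then
has positive derivative for $\rho<p$.

Write each coordinate of $\varphi^nm$ as
$\sum_{0\leq i<p^n}u^i\varphi^n(\ell_i(m))$. This gives finitely many
$\HH[1/u]$-linear forms $\ell$, and rational numbers $k_\ell$, such that
\[
\nu^{(n)}_\rho(m)=\min_\ell\bigl(v_\rho(\ell(m))+k_\ell\rho\bigr).
\]
Let $\rho$ be irrational, and let $\ell_0$ attain this minimum for $m=\x$. Then
$-\ell_0(\y)/\ell_0(\x)$ is a Laurent series converging near the circle
$v(u)=\rho$. If $g$ is a Laurent polynomial sufficiently close to it, then
$\z=\y+g\x$ satisfies
\begin{equation}\label{eq:orth}
\nu^{(n)}_\rho(F\x+F'\z)=\min\{\nu^{(n)}_\rho(F\x),\nu^{(n)}_\rho(F'\z)\}
\qquad(F,F'\in\HH[1/u]).
\end{equation}
Consequently $Q^{(n)}(\rho)=\nu^{(n)}_\rho(\z)$, and
\[
Q^{(n)}(\rho)+\nu^{(n)}_\rho(\x)=\min_{\ell,\ell'}
\Bigl(v_\rho\bigl(\ell(\x)\ell'(\y)-\ell'(\x)\ell(\y)\bigr)
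+(k_\ell+k_{\ell'})\rho\Bigr).
\]
So $Q^{(n)}$ extends to a continuous piecewise affine function, and we may fix
an irrational $\rho<p$ at which its derivative exceeds $t/(p-1)$. Take $\z$ as
above for this $\rho$.

Near $\rho$ all our functions are affine with rational coefficients, so their
values at $\rho$ determine their derivatives there. Hence \eqref{eq:orth} shows
that the derivative at $\rho$ of $\nu^{(n)}(m)$ is positive for non-zero
$m\in\HH\x+\HH\z$. As $t\leq p-1$, it also shows that this derivative exceeds
$t/(p-1)$ for non-zero $m\in u\HH\x+\HH\z$.

Let $\gN$ and $\gN'$ be the intersections of these two modules with $\gM[1/u]$.
They lie between $u^k\gM$ and $u^{-k}\gM$ for some $k$, and are $p$-saturated in
$\gM[1/u]$. So their reductions $\Lambda$ and $\Lambda'$ are lattices in
$\Dbar$, and $\gN$, $\gN'$ are free over $\OO[[u]]$. They span $\HH\x+\HH\z$ and
$u\HH\x+\HH\z$ over $\HH$, and therefore
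\[
\textstyle\bigwedge^2\gN=u^{-M}\bigwedge^2\gM,\qquad
\bigwedge^2\gN'=u\bigwedge^2\gN.
\]
This gives the colength, and shows that the determinant has order $H-(p-1)M=N$.

Finally, let $m\in\gM[1/u]$ have non-zero reduction $\overline{m}$. The initial
derivative of the concave function $\nu^{(n)}(m)$ is
$p^{-n}\ord_u(\varphi^n\overline{m})$. This is at least its derivative at
$\rho$, and it is at most $\theta(\overline{m})$ because $\gM$ is
$\varphi$-stable. The bounds on $\theta$ follow.
\end{proof}

\begin{cor}\label{cor:necessary}
We have $\Vbar\in\cR(h)$.
\end{cor}

\begin{proof}
If $\gamma<e$ then $\Sigma=\{0,\dots,N\}$. If $\gamma\geq e$ then $t=\gamma$.

Suppose that $\Dbar$ is reducible. The lattice $\Lambda$ induces lattices on a
stable line and on the quotient, with exponents $n$ and $N-n$, say. The values
of $\theta$ on their generators are $n/(p-1)$ and $(N-n)/(p-1)$, so $0<n<N$. One
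of the two induced lattices is also induced by $\Lambda'$, so one of the
exponents exceeds $t$. Hence $n\in\Sigma$ in both cases.

Suppose that $\Dbar$ is irreducible. Let $m_0,m_1$ be a monomial basis of
$\init(\Lambda)$, and put $\theta_i=\theta(m_i)$, with $0<\theta_1\leq\theta_0$.
Then $\theta_0+\theta_1=N/(p-1)$. One of the $m_i$ lies in $\init(\Lambda')$, so
$\theta_0>t/(p-1)$. The exponents are $n=p\theta_1-\theta_0\leq N/2$ and $N-n$.
If $\gamma\geq e$ then $\theta_1<e/(p-1)$, and so
$n<(pe-\gamma)/(p-1)\leq e$. Thus $n\in\Sigma$ provided that $n\geq0$.

If $n<0$, then $1\leq-n<\theta_0<N/(p-1)$, so that $N\geq p$. The character
$(\omega'_0)^n(\omega'_1)^{N-n}$ depends only on $n$ modulo $p+1$. If $\gamma<e$
we replace $n$ by its residue in $\{0,\dots,p\}\subset\Sigma$. If $\gamma\geq e$
then $N\leq2(p-1)$, so $n=-1$, and we replace it by $p\in\Sigma$.
\end{proof}

\section{Integral models}\label{sec:models}

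We return to an arbitrary field $K$, and assume throughout this section that
\[
0<s<\frac{1}{3e+9}.
\]
In particular $s<1/12$. Let $\cP$ be the $ef$-dimensional space of tuples
$P=(P_j)$ of polynomials over $L$ of degree less than $e$.

\subsection{Solving the differential equation}

Fix constants $(a_j,\delta_j)$. Let $\mathcal{B}_j$ be the span of the $u^k$
with $-pM_{j-1}-\gamma_j\leq k\leq0$ and $p\nmid k+\gamma_j$.

\begin{prop}\label{prop:solve}
For each $P\in\cP$ there are unique $\beta_j\in\mathcal{B}_j$ and
$w_j\in u^{-M_j}\HH_{2/3}$ such that \eqref{eq:ode} holds with
$b_j=u^{\gamma_j}(uP_j+\beta_j)$. Moreover
\[
v_\rho(\beta_j)\geq v_0(P)+1-2s\qquad(0\leq\rho\leq2/3).
\]
\end{prop}

\begin{proof}
All valuations in this proof are $v_{2/3}$. We say that an operator \emph{gains}
$x$ if it raises valuations by at least $x$, where $x$ may be negative. Write
$w_j=w_j^++w_j^-$ for the decomposition into positive and non-positive degrees,
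and put
\[
Z_j=w_j^++(\partial+\gamma_j)\beta_j-c_j(0)u^{-\gamma_j}\varphi(w^-_{j-1}).
\]
The three terms involve disjoint sets of exponents. Since $\gamma_j<p$, the map
$(\beta,w)\mapsto Z$ is a bijection onto
$\bigoplus_ju^{-pM_{j-1}-\gamma_j}\HH_{2/3}$. The operator $\partial+\gamma_j$
preserves valuations on $\mathcal{B}_j$. After division by $u^{\gamma_j}$,
equation \eqref{eq:ode} becomes $(1+\Phi_-+\Phi_++\Psi)Z=Y$, where
\begin{align*}
(\Phi_-Z)_j&=w_j^-,\qquad
(\Phi_+Z)_j=-c_ju^{-\gamma_j}\varphi(w^+_{j-1}),\\
(\Psi Z)_j&=(\epsilon_j-1)w_j-p\varphi(\lambda_{j-1})\beta_j
-(c_j-c_j(0))u^{-\gamma_j}\varphi(w^-_{j-1}),\\
Y_j&=(p\varphi(\lambda_{j-1})-\partial-\gamma_j)(uP_j).
\end{align*}

The operator $\Phi_+$ kills the non-positive degrees and has image in positive
degrees. From component $j-1$ to component $j$ it gains $v(a_ja_{j-1})$, so
$\Phi_+^f$ gains $2s$. The operator $\Phi_-$ kills the positive degrees and has
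image in non-positive degrees. From component $j$ to component $j-1$ it gains
$\frac23\gamma_j-v(a_ja_{j-1})$. As some $\gamma_j$ is non-zero, $\Phi_-^f$
gains $2/3-2s>0$, and every power of $\Phi_-$ gains $-2s$. Since
$\Phi_+\Phi_-=\Phi_-\Phi_+=0$, the operator $1+\Phi_-+\Phi_+$ is invertible, and
its inverse gains $-2s$.

By \eqref{eq:eps} and \eqref{eq:sizes}, $\Psi$ gains $1/3-2s$, and it gains
$1/3$ on series supported in positive degrees. As $4s<1/3$, the operator
$1+\Phi_-+\Phi_++\Psi$ is invertible, and its inverse also gains $-2s$. This
proves existence and uniqueness.

The tuple $Z^0=(1+\Phi_+)^{-1}Y$ is supported in positive degrees, and has
valuation at least $v_0(P)+2/3$. So
$Z-Z^0=-(1+\Phi_-+\Phi_++\Psi)^{-1}\Psi Z^0$ has valuation at least
$v_0(P)+1-2s$. This gives the bound for $\rho=2/3$. The bound for smaller $\rho$
follows, since $\beta_j$ has no terms of positive degree.
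\end{proof}

Let $\cM(P)$ be the resulting extension of $\cM^{(2)}$ by $\cM^{(1)}$. Its class
is linear in $P$. In the basis $\x_j,\y_j$ its Frobenius matrices are
\[
T_j=\begin{pmatrix}a_j&uP_j+\beta_j\\0&\delta_ja_j^{-1}E_j\epsilon_j
\end{pmatrix}\Delta_j,
\]
and we will compare them with
\[
T^0_j=\begin{pmatrix}a_j&uP_j\\0&\delta_ja_j^{-1}E_j\end{pmatrix}\Delta_j.
\]
The $\varphi$-module with matrices $T_j^0$ also carries a connection. Indeed, if
$\epsilon_j$ is replaced by $1$, both in \eqref{eq:ode} and in the definition of
$\lambda_j$, then $\beta=0$ and $w=(1+\Phi_+)^{-1}Y$ is a solution, with
$w_j\in u\HH_{2/3}$.

Multiplying the $\x_j$ and $\y_j$ by elements of $L^\times$ changes
$(a_j,\delta_j,P_j)$ but preserves $\prod a_j$ and $\prod\delta_j$. If the new
$a_j$ are integral and the new $\delta_j$ are units, we call this a
\emph{rescaling}. By the uniqueness in Proposition \ref{prop:solve}, it does not
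change the isomorphism class of $\cM(P)$.

\subsection{Barsotti--Tate models}

Let $\cI\subset M_2(\HH)$ be the ring of matrices which are lower triangular
modulo $u$. As $\gamma_j<p$, it is stable under
$X\mapsto\Delta_j\varphi(X)\Delta_j^{-1}$.

\begin{defn}
A \emph{model} is a tuple $B$ of matrices $B_j\in\cI\cap M_2(\OO[[u]])$ with
$B_{j,11}(0)=a_j$ and $\det B_j=\delta_jE_j$. It is a \emph{model of}
$P\in\cP$ if there are $\Theta_j\in\SL_2(\HH)$, lower triangular unipotent
modulo $u$, such that
\[
B_j\Delta_j\varphi(\Theta_{j-1})=\Theta_jT_j^0.
\]
\end{defn}

The matrices $B_j\Delta_j$ encode a Breuil--Kisin module of height one with tame
descent data, as in \cite{LLHLM}. We have $v(B_{j,22}(0))=e-v(a_j)>0$, and some
$a_j$ lies in $\m$. So the reductions $\Bbar_j$ satisfy the hypotheses of Lemma
\ref{lem:shape}.

\begin{lem}\label{lem:division}
Let $0<\rho<1$ and $F_j\in u\HH_\rho$. There are unique $P\in\cP$ and
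$g_j\in u\HH_\rho$ with
\begin{equation}\label{eq:division}
uP_j+\delta_ja_j^{-1}E_jg_j=F_j+a_ju^{-\gamma_j}\varphi(g_{j-1}).
\end{equation}
If $v_\rho(F)\geq\rho$, then $v_\rho(g)\geq(1-2e)\rho$ and $v_0(P)\geq-2e\rho$.
If all the $F_j$ lie in $u\HH$, then so do the $g_j$.
\end{lem}

\begin{proof}
By Weierstrass division, each $F\in u\HH_\rho$ is uniquely
$\rmd(F)+E_j\quo(F)$, with $\quo(F)\in u\HH_\rho$ and with $\rmd(F)$ in the span
of $u,\dots,u^e$. Both operations preserve $u\OO[u]$, and both
$v_\rho(\quo(F))$ and $v_0(\rmd(F))$ are at least $v_\rho(F)-e\rho$. We must
solve
\[
g_j=\delta_j^{-1}a_j\quo\bigl(F_j+a_ju^{-\gamma_j}\varphi(g_{j-1})\bigr).
\]
Give $u\HH_\rho$ the valuation
$v^*(\sum x_ku^k)=\min_k\bigl(v(x_k)+\rho\max(k,e+1)\bigr)$, so that
$v_\rho\leq v^*\leq v_\rho+e\rho$. The map
$g\mapsto\quo(u^{-\gamma_j}\varphi(g))$ does not decrease $v^*$. Indeed, for
$k\leq e+1$ it sends $u^k$ into $u\OO[u]$, and for $k>e+1$ we have
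$pk-\gamma_j-e\geq k$. As $v(a_j)\geq0$ and $s>0$, there is a unique solution,
and $v^*(g)\geq v_\rho(F)-e\rho$.

Suppose that $v_\rho(F)\geq\rho$. Then $v^*(g)\geq(1-e)\rho$, which gives the
bound on $g$. Next, $v_0(\rmd(F_j))\geq(1-e)\rho$. Consider a term $x_ku^k$ of
$g_{j-1}$. If $k\leq e+1$, its contribution to $P_j$ has
$v_0\geq v(x_k)\geq-2e\rho$. If $k>e+1$, its contribution has
$v_0\geq v(x_k)+k\rho\geq(1-e)\rho$. This gives the bound on $P$. The last
assertion follows from uniqueness, on letting $\rho\to0$.
\end{proof}

\begin{lem}\label{lem:eigenvector}
Let $B$ be a model. There are unique $\xi_j,\eta_j\in L[[u]]$ with $\xi_j(0)=1$
and
\[
a_j\begin{pmatrix}\xi_j\\ \eta_j\end{pmatrix}
=B_j\Delta_j\begin{pmatrix}\varphi(\xi_{j-1})\\ \varphi(\eta_{j-1})\end{pmatrix}.
\]
They lie in $\HH$ and have no common zero. For every $\rho>s$ we have
$v_\rho(\xi_j-1)>0$ and $v_\rho(\eta_j)\geq-v(a_j)$.
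\end{lem}

\begin{proof}
Put $s_j=v(a_j)$. We have $a_j\eta_j(0)=B_{j,21}(0)$ if $\gamma_j\neq0$, and
$a_j\eta_j(0)=B_{j,21}(0)+B_{j,22}(0)\eta_{j-1}(0)$ otherwise. Starting from an
index with $\gamma_j\neq0$, we see that this determines the $\eta_j(0)$, and
that $v(\eta_j(0))\geq-s_j$. For $n\geq1$, the coefficients of $u^n$ are
$a_j^{-1}$ times integral combinations of coefficients of index at most $n/p$.
So they are determined, and have valuation at least $-s(2+\log_pn)$. Thus
$\xi_j,\eta_j\in\HH$.

The two estimates hold for large $\rho$. Suppose that they hold at $p\rho$,
where $\rho>s$. We have $(1+\gamma_j)\rho>s_j+s_{j-1}$. This is clear if
$\gamma_j\geq1$, while if $\gamma_j=0$ then $f\geq2$ and $s_j+s_{j-1}\leq s$. So
the right hand side of
\[
a_j(\xi_j-\varphi(\xi_{j-1}))=(B_{j,11}-a_j)\varphi(\xi_{j-1})
+B_{j,12}u^{\gamma_j}\varphi(\eta_{j-1})
\]
has $v_\rho>s_j$. Also $v_\rho(B_{j,22})\geq\min(e-s_j,\rho)\geq s_{j-1}$, so
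$v_\rho(a_j\eta_j)\geq0$. Hence the estimates hold at $\rho$, and therefore for
all $\rho>s$.

A common zero $u_0$ of $\xi_j$ and $\eta_j$ must have $0<v(u_0)\leq s$. Then
$B_j\Delta_j$ is invertible at $u_0$, so $u_0^p$ is a common zero of $\xi_{j-1}$
and $\eta_{j-1}$. Iterating this gives a contradiction.
\end{proof}

\begin{prop}\label{prop:models}\leavevmode
\begin{enumerate}
\item Every model is a model of some $P\in\cP$.
\item Every non-zero $P\in\cP$ has a model, after a rescaling.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $\HH$ is a B\'ezout domain, we can complete the column of Lemma
\ref{lem:eigenvector} to a matrix $\Theta_j\in\SL_2(\HH)$, which we may take to
be lower triangular unipotent modulo $u$. Then
$\Theta_j^{-1}B_j\Delta_j\varphi(\Theta_{j-1})\Delta_j^{-1}$ lies in $\cI$ and
is upper triangular. Its diagonal entries are $a_j$ and $\delta_ja_j^{-1}E_j$,
and its upper right entry is some $F_j\in u\HH$. Take $P$ and $g_j$ from Lemma
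\ref{lem:division}, and add $g_j$ times the first column of $\Theta_j$ to the
second.

(2) Let $K'=K(\pi^{1/(q-1)})$ and $\Gamma=\Gal(K'/K)$. We apply Theorem
\ref{thm:kisin} to $K'$, with a coordinate $z$ such that $z^{q-1}=u$. On each
component, $\Gamma$ acts on $z$ through a faithful character. Put
$l_j=\sum_{i=0}^{f-1}p^i\gamma_{j-i}$, so that $1\leq l_j\leq q-1$ and
$pl_{j-1}-l_j=(q-1)\gamma_j$. Let $\x_j,\y_j$ now denote a basis in which
$\varphi$ has the matrices $T^0_j$. Let $\cM'$ be the module over the open
$z$-disc with basis $\x_j,\,z^{-l_j}\y_j$. Its Frobenius matrices are
\[
\begin{pmatrix}a_j&z^{-l_j}uP_j\\0&\delta_ja_j^{-1}E_j\end{pmatrix}.
\]
With the connection described above, it corresponds to a filtered module $D'$
over $K'$ with jumps $0$ and $1$. The group $\Gamma$ acts on $\cM'$ fixing
$\x_j$ and $\y_j$, and hence acts on $D'$.

The eigenvalues of $\varphi^f$ on $D'$ have valuations $s$ and $ef-s$, whose
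difference is not an integer. So the monodromy operator vanishes, and the only
proper non-zero subobjects are the two eigenlines $D'_1$ and $D'_2$. The jumps
of $D'_1$ are $0$. The embeddings of $K'$ at which $D'_2$ has jump $1$ form a
$\Gamma$-stable set, so they number $(q-1)k$ for some integer $k\leq ef$. Weak
admissibility is the inequality $k\leq ef-s$, which can only fail if $k=ef$. In
that case $D'$, and so $\cM'$, would split. Averaging a splitting over $\Gamma$
would give $g_j\in u\HH$ such that the $\y_j-g_j\x_j$ span a $\varphi$-stable
line. This is \eqref{eq:division} with $F=0$, which forces $P=0$. Hence $D'$ is
weakly admissible.

It follows that $\cM'$ descends to a $\varphi$-module $\gM'$ over $\OO[[z]]$. We
may assume that $\gM'$ is $\Gamma$-stable, on replacing it by the double dual of
the sum of its translates. As $\Gamma$ has order prime to $p$, there is a basis
$m_j,m'_j$ of $\gM'_j$ consisting of eigenvectors with the same characters as
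$\x_j$ and $z^{-l_j}\y_j$. We may take $m_j$ proportional to $\x_j$ modulo $z$;
this is automatic unless $l_j=q-1$.

Let $\Theta_j$ be the matrix expressing $\x_j,\y_j$ in terms of
$m_j,\,z^{l_j}m'_j$. Its entries are $\Gamma$-invariant, hence functions of $u$,
and our choices ensure that $\Theta_j\in\cI^\times$. The matrices of $\varphi$
in the basis $m_j,\,z^{l_j}m'_j$ have coefficients in $\OO$, and equal
$\Theta_jT_j^0\varphi(\Theta_{j-1})^{-1}=B_j\Delta_j$ with $B_j\in\cI$. Multiply
$\x_j$ and $\y_j$ by scalars to make $\Theta_j$ unipotent modulo $u$. Then
$\det\Theta_j\in1+u\OO[[u]]$, and multiplying $m'_j$ by this unit we get
$\det\Theta_j=1$. Now $B_{j,11}(0)=a_j$ and $\det B_j=\delta_jE_j$ for the new
$a_j$ and $\delta_j$. These are therefore integral, and the $\delta_j$ are units
because their product is.
\end{proof}

\subsection{Comparison of the reductions}

The next lemma is a variant of an approximation argument of Kedlaya
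\cite[\S6.1]{Ked}. Related arguments are used to compute reductions of large
slope in \cite{BL}.

\begin{lem}\label{lem:approx}
Let $B$ be a model, put $A_j=B_j\Delta_j$, and let $0<\varrho<1/p$. Let $G_j$ be
invertible matrices of Laurent series converging on $0<v(u)\leq\varrho$, with
\[
v_\varrho(G_j-1)>p(e+1)\varrho.
\]
Then the $\varphi$-module over the Robba ring with matrices $A_jG_j$ has a basis
in which the matrices are $A_jG_j^\infty$, where all the coefficients of
$G_j^\infty-1$ lie in $\m$.
\end{lem}

\begin{proof}
Let $X_j$ be the part of $G_j$ in degrees greater than $p(e+1)$, and put
$U_j=A_j(1+X_j)A_j^{-1}$. For $0<\rho<1$ we have $v_\rho(A_j)\geq0$ and
$v_\rho(A_j^{-1})\geq-N_j\rho$. Since $N_j\leq(p-1)(e+1)$, we get
$v_\varrho(U_j-1)\geq v_\varrho(X)-N_j\varrho>0$, and
\[
v_{p\varrho}(U_j-1)\geq v_\varrho(X)+(p-1)(p(e+1)+1)\varrho-pN_j\varrho
\geq v_\varrho(X)+\varrho.
\]
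Changing basis by $U_j$ replaces $G_j$, on the circle $v(u)=\varrho$, by
$(1+X_j)^{-1}G_j\varphi(U_{j-1})$. This differs from $G_j-X_j$ by a matrix of
valuation at least $v_\varrho(X)+\varrho$. So $v_\varrho(G-1)$ does not
decrease, while $v_\varrho(X)$ increases by at least $\varrho$.

Iterating, we obtain matrices $U_j^\infty$, invertible on
$\varrho\leq v(u)\leq p\varrho$, such that
\begin{equation}\label{eq:U}
U_j^\infty=A_jG_j\varphi(U_{j-1}^\infty)(A_jG_j^\infty)^{-1}
\end{equation}
on the circle $v(u)=\varrho$. Here $G^\infty_j-1$ has no terms of degree greater
than $p(e+1)$, and has $v_\varrho>p(e+1)\varrho$. It therefore has $v_\rho>0$
for all $0\leq\rho\leq\varrho$. So its coefficients lie in $\m$, and
$G_j^\infty$ is invertible on $0<v(u)\leq\varrho$. Repeated use of \eqref{eq:U}
now continues $U_j^\infty$ to an invertible matrix on $0<v(u)\leq p\varrho$.
\end{proof}

\begin{prop}\label{prop:compare}
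Let $B$ be a model of $P$. Then $\cM(P)$ comes from a crystalline representation
$V$ of weight $h$ with Frobenius eigenvalue $a$, and $\Vbar$ is the semisimple
representation attached to the matrices $\Bbar_j\Delta_j$.
\end{prop}

\begin{proof}
As $(3e+6)s<1$, we may choose $\rho>s$ with
\begin{equation}\label{eq:rho}
5s+(3e+1)\rho<1.
\end{equation}
The first column of $\Theta_j$ is the one in Lemma \ref{lem:eigenvector}, so
$\xi_j$ is a unit of $\HH_\rho$. The second column therefore has entries
$g_j\xi_j$ and $\xi_j^{-1}+g_j\eta_j$, for some $g_j\in u\HH_\rho$. The upper
right entry of the equation $B_j\Delta_j\varphi(\Theta_{j-1})=\Theta_jT_j^0$,
divided by $u^{\gamma_j}\xi_j$, is \eqref{eq:division} with
\[
F_j=\frac{B_{j,12}}{\xi_j\varphi(\xi_{j-1})}.
\]
As $v_\rho(F)\geq\rho$, Lemma \ref{lem:division} gives $v_0(P)\geq-2e\rho$ and
$v_\rho(g)\geq(1-2e)\rho$. So the two columns of $\Theta_j$ have $v_\rho$ at
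least $-s$ and $(1-2e)\rho-s$ respectively.

Now $\Theta_jT_j\varphi(\Theta_{j-1})^{-1}=B_j\Delta_jG_j$, where
\[
G_j=\varphi(\Theta_{j-1})\begin{pmatrix}1&C_j\\0&\epsilon_j\end{pmatrix}
\varphi(\Theta_{j-1})^{-1},\qquad
C_j=a_j^{-1}u^{\gamma_j}\bigl(\beta_j-(\epsilon_j-1)uP_j\bigr).
\]
Put $\varrho=\rho/p$. The matrix $G_j$ is invertible on $0<v(u)\leq\varrho$, and
\[
G_j-1=\varphi(\Theta_{j-1})\begin{pmatrix}C_j\\ \epsilon_j-1\end{pmatrix}
\begin{pmatrix}-\varphi(\eta_{j-1})&\varphi(\xi_{j-1})\end{pmatrix}.
\]
By \eqref{eq:eps} and Proposition \ref{prop:solve} we have
$v_\varrho(\epsilon_j-1)\geq1-\rho$ and $v_\varrho(C_j)\geq1-3s-2e\rho$. Hence,
by \eqref{eq:rho},
\[
v_\varrho(G_j-1)\geq1-5s-2e\rho>(e+1)\rho=p(e+1)\varrho.
\]
Lemma \ref{lem:approx} now shows that $\cM(P)$ is \'etale, and gives a basis in
which the matrices of $\varphi$ reduce to $\Bbar_j\Delta_j$. The result follows
from Theorem \ref{thm:kisin}.
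\end{proof}

\subsection{Explicit lifts}

It remains to lift the matrices of Lemma \ref{lem:shape}. The antidiagonal lift
below is the Breuil--Kisin counterpart of the strongly divisible modules of
\cite[\S6.2]{GS}, which likewise depend on a factorisation of $p$ in $\m$.

\begin{lem}\label{lem:lifts}
Let the $\Bbar_j$ be diagonal or antidiagonal matrices as in the last sentence
of Lemma \ref{lem:shape}. After enlarging $L$, there are constants
$(a_j,\delta_j)$ and a model $B$ with reduction $(\Bbar_j)$.
\end{lem}

\begin{proof}
Up to right multiplication by a diagonal element of $\GL_2(\F)$, which we lift
to a diagonal element of $\GL_2(\OO)$, each $\Bbar_j$ is one of
\[
\begin{pmatrix}1&0\\0&u^e\end{pmatrix},\qquad
\begin{pmatrix}0&u^{e-k}\\-u^k&0\end{pmatrix}\ \ (0\leq k<e),\qquad
\begin{pmatrix}u^k&0\\0&u^{e-k}\end{pmatrix}\ \ (0<k<e).
\]
Let $x_j\in L$ satisfy $0<v(x_j)\leq s$, so that $p/x_j\in\m$. In the third case
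we have $(u^k+x_j)(u^{e-k}+E_j(0)/x_j)=E_j+uR$ with $R\in\m[u]$. After enlarging
$L$, choose a non-zero $y\in\m$ with $R/y\in\m[u]$. The three matrices lift to
\[
\begin{pmatrix}1&0\\0&E_j\end{pmatrix},\qquad
\begin{pmatrix}x_j&u^{e-k}\\-u^k&(E_j-u^e)/x_j\end{pmatrix},\qquad
\begin{pmatrix}u^k+x_j&yu\\R/y&u^{e-k}+E_j(0)/x_j\end{pmatrix}.
\]
Each of these is integral, lower triangular modulo $u$, and of determinant
$E_j$. At least one $\Bbar_j$ is of the second or third kind, so we can choose
the $x_j$ with $\prod_jB_{j,11}(0)=a$.
\end{proof}

\section{The main theorems}\label{sec:main}

We now put the preceding sections together. Recall that $p$ is any prime, that
the weights $h_\kappa\geq1$ are arbitrary, and that a uniformiser of $K$ has
valuation one.

\begin{thm}\label{thm:general}
Let $K$ be a finite extension of $\Qp$ with ramification index $e$, and let
$a\in\Qpbar$ satisfy $0<v(a)<1/(3e+9)$. As $V$ runs over the two-dimensional
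crystalline representations of $G_K$ of weight $h$ having $a$ as a Frobenius
eigenvalue, $\Vbar$ runs over exactly the set $\cR(h)$.
\end{thm}

\begin{proof}
Let $V$ be such a representation. By section \ref{sec:triangular} it gives a
non-split extension of $\cM^{(2)}$ by $\cM^{(1)}$, for some constants. We
compute the space of all extensions in terms of filtered modules. The valuations
of the two Frobenius eigenvalues differ by $\sum h_\kappa-2s\notin\Z$. So the
monodromy operator vanishes, and the underlying $\varphi$-module splits
uniquely. An extension is then given by a line complementary to the subobject at
each $\kappa$. Hence the space of extensions has dimension $ef=\dim\cP$.

If $P\neq0$, then $\cM(P)$ is \'etale by Propositions \ref{prop:models}(2) and
\ref{prop:compare}, and is therefore non-split. So the linear map
$P\mapsto[\cM(P)]$ is injective, hence bijective, and $V$ corresponds to
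$\cM(P)$ for some $P\neq0$. The same two propositions and Lemma \ref{lem:shape}
show that $\Vbar\in\cR(h)$.

Conversely, by Lemmas \ref{lem:shape} and \ref{lem:lifts}, every element of
$\cR(h)$ is attached to the matrices $\Bbar_j\Delta_j$ for some model $B$.
Propositions \ref{prop:models}(1) and \ref{prop:compare} then provide the
required $V$.
\end{proof}

In the totally ramified case we obtain the whole range of slopes less than one.
We write out the answer, with $\omega$ and $\omega_2$ denoting fundamental
characters of niveau one and two.

\begin{thm}\label{thm:ramified}
Let $K$ be a totally ramified extension of $\Qp$ of degree $e\geq2$. Let $N$ be
the integer with $e<N\leq e+p-1$ and $N\equiv\sum_\kappa h_\kappa\pmod{p-1}$. A
semisimple representation $G_K\to\GL_2(\Fpbar)$ is the semisimplified reduction
of a crystalline representation of weight $h$ and slope strictly between $0$ and
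$1$ if and only if it is either
\begin{enumerate}
\item a sum of two characters, with restriction to inertia
$\omega^n\oplus\omega^{N-n}$ for some $1\leq n\leq e-1$; or
\item irreducible, with restriction to inertia
$\omega_2^{\,n+p(N-n)}\oplus\omega_2^{\,pn+N-n}$ for some $0\leq n\leq e-1$.
\end{enumerate}
\end{thm}

\begin{proof}
By the symmetry $n\mapsto N-n$ of $\Sigma$, the representations listed form the
set $\cR(h)$. The condition is necessary by Corollary \ref{cor:necessary}, and
sufficient by Theorem \ref{thm:general}.
\end{proof}

\begin{rem}
The hypothesis $e\geq2$ in Theorem \ref{thm:ramified} cannot be removed. For
$K=\Qp$ the set $\cR(h)$ contains only irreducible representations, whereas by
\cite{BG13} reducible reductions occur in slope $1/2$ when $p>2$, $h>2$ and
$h\equiv2\pmod{p-1}$. For the same reason, no bound larger than $1/2$ is valid
in Theorem \ref{thm:general} for all $K$. We have not proved that $1/2$ itself
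is a valid bound.
\end{rem}

\end{document}
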